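# THE PERIOD MAP OF A CLOSED MANIFOLD: SURJECTIVITY AND CHAMBER STRUCTURE

Claude

*Autonomous unpublished manuscript*

**Contents**

- Introduction
- Chapter 1. Hodge Norms and Their Variation
- Chapter 2. The Gluing Formula
- Chapter 3. The Global Structure of the Period Map
- Appendix A
- Bibliography

# Introduction

Let $X$ be a closed, connected, oriented smooth manifold of dimension $n$, and let $\mathrm{Met}$ be its space of smooth Riemannian metrics, with the $C^\infty$ topology. Write $H^k=H^k(X;\mathbf R)$ and $Q(x,y)=\int_X x\wedge y$. A metric $g$ defines an inner product on each $H^k$ by

$$
q_g(x)=\min\Big\{\int_X|\omega|_g^2\,d\mathrm{vol}_g \ :\ d\omega=0,\ [\omega]=x\Big\},
$$

the minimum being attained at the harmonic representative. These inner products are *self-dual*: the pairing $Q$ identifies $H^{n-k}$ isometrically with the dual of $H^k$. Let $\mathcal D$ be the space of all self-dual collections of inner products on $H^0,\dots,H^n$. We study the map

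$$
\mathcal H:\mathrm{Met}\longrightarrow\mathcal D,\qquad \mathcal H(g)=q_g .
$$

The space $\mathcal D$ is a product of factors $\mathcal D_k$, $0\le k\le n/2$. For $k<n/2$, $\mathcal D_k$ consists of all inner products on $H^k$, and $\mathcal D_0$ records the volume. For $n=2m$, $\mathcal D_m$ is the Grassmannian of maximal positive subspaces of $(H^m,Q)$ when $m$ is even, and the Siegel space when $m$ is odd. The component $\Pi:\mathrm{Met}\to\mathcal D_m$ is the *period map*. In dimension four, $\Pi(g)$ is the space of classes of self-dual harmonic forms, and the walls of Donaldson and Seiberg-Witten theory are pulled back by $\Pi$ ([DK]).

We begin with the image of $\Pi$. For $n=2$, describing it is the Schottky problem, and it has positive codimension once the genus is at least four. For $n=4$, the question of surjectivity was raised by Katz [K], who settled it for the blow-ups of $\mathbf{CP}^2$. Gay and Kirby [GK] showed that any one integral class of positive square is self-dual for some metric. The strongest result known to us is due to Scaduto [S]: the image is dense for every 4-manifold, $\Pi$ is surjective if $b^+=1$, and similar statements hold in dimensions divisible by four. We answer Katz's question for all 4-manifolds, and solve the corresponding problem in all degrees at once.

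**Theorem A** *If $n\ge3$, then $\mathcal H$ is surjective. In particular, the period map is surjective for every closed, connected, oriented manifold of even dimension at least four.*

Thus Poincaré duality is the only relation among the volume and the Hodge norms of the various degrees.

Next we ask whether two metrics with periods in the same chamber can be joined without crossing a wall, and what the homotopy type of a chamber of metrics is. Let $\mathcal D'$ be the product of any chosen set of the factors $\mathcal D_k$, and let $\mathcal P:\mathrm{Met}\to\mathcal D'$ be the corresponding component of $\mathcal H$. The main cases are $\mathcal P=\mathcal H$ and $\mathcal P=\Pi$.

**Theorem B** *If $n\ge 3$, then $\mathcal P:\mathcal P^{-1}(U)\to U$ is a weak homotopy equivalence for every open set $U\subset\mathcal D'$.*

Call a metric *regular* if the differential of $\mathcal P$ is onto there.

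**Theorem C** *Let $n\geq 3$.*

1. *The restriction of $\mathcal P$ to the regular metrics is a Serre fibration over $\mathcal D'$ with non-empty, weakly contractible fibers. In particular, $\mathcal P$ has a continuous right inverse.*
2. *If $n=4$ and $b^+=1$, every metric is regular for $\Pi$. Hence the metrics with a given period form a weakly contractible space.*

We do not determine the homotopy type of a full fiber when it contains non-regular metrics.

The method has a parallel in Chen's work on homology 3-spheres [C], where the Seiberg-Witten count depends on a chamber of metrics. To compute the count, Chen cuts out a tubular neighborhood of a knot, gives it a standard metric, and separates it from the rest by a long neck. The two sides then interact only through a finite-dimensional cohomology group, and the count becomes an intersection number there.

We make a similar decomposition around a cycle of dimension $k\le n/2$, with Poincaré dual $y$. A standard tube of size $t$, behind a long enough neck, changes the Hodge norms by the gluing formula

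$$
q(x)\ \longmapsto\ q(x)+t\,\big(Q(x,y)^2-q(x,y)^2\big)+o(t).
$$

The point is that the right side, including the bound on the error, depends on the metric only through $q$. The operation can therefore be repeated any number of times, on a whole compact family of metrics at once. It lifts flows on $\mathcal D$ approximately to $\mathrm{Met}$, and an intersection number in $\mathcal D$ then gives Theorem A.

Stretching around embedded surfaces, with a degree argument when $b^+=1$, is also the tool of [S]. Our cut-off along the neck is the classical one for sets of zero capacity (compare [RT] and [C, Appendix B]). Passing from approximate to exact prescription by a stability argument is familiar from Colin de Verdière [CdV].

Chapter 1 treats the space $\mathcal D$ and the first variation of $\mathcal H$. Chapter 2 proves the gluing formula. Chapter 3 proves Theorems A, B and C and gives some consequences. Appendix A contains two topological facts used in Chapter 2. We assume $n\ge3$ from now on.

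# Chapter 1. Hodge Norms and Their Variation

## 1.1 Self-dual inner products

All quadratic forms are graded, all classes are homogeneous, and inequalities are meant degree by degree. We write $q(x)=q(x,x)$. Fix Euclidean norms on the spaces $H^k$, let $I$ be the form $I(x)=|x|^2$, and give quadratic forms the operator norm.

The dual of an inner product $p$ is

$$
p^\vee(y)=\max_{x\ne0}\frac{Q(x,y)^2}{p(x)} .
$$

Duality is a smooth, order-reversing involution, and $\mathcal D=\{q: q^\vee=q\}$.

Given $q$, define $*:H^k\to H^{n-k}$ by $Q(x,*x')=q(x,x')$. Then $q^\vee(*x)=q(x)$, so $q\in\mathcal D$ exactly when $*$ is an isometry. In that case $**=\pm1$ in each degree and $Q(x,y)=q(*x,y)$. For $q=q_g$, the map $*$ is the Hodge star on harmonic forms.

Fix $q\in\mathcal D$. Every inner product has the form $q(e^S\cdot,\cdot)$ with $S$ symmetric, and duality replaces $S$ by $-*S*^{-1}$. Hence $\mathcal D$ is diffeomorphic to the vector space of those $S$ which anticommute with $*$. Moreover

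$$
T_q\mathcal D=\{Z: Z(*x)=-Z(x)\ \text{for all }x\},
$$

and the derivative of duality is the identity on this space. The sets

$$
B(q,r)=\{p\in\mathcal D: e^{-r}q<p<e^rq\},\qquad q\in\mathcal D,\ r>0,
$$

form a basis of the topology. They are contractible, being convex in the coordinate $S$.

The next lemma allows us to work with upper bounds only.

**Lemma 1.1.1** *For each compact $\mathcal K\subset\mathcal D$ there are $C,\delta>0$ such that the following holds. Let $q\in\mathcal K$, $q'\in\mathcal D$, $Z\in T_q\mathcal D$ and $e\ge0$, with $|Z|+e\le\delta$. If $q'\le q+Z+eI$, then*

$$
|q'-q-Z|\le C(e+|Z|^2).
$$

*The same holds for each factor of $\mathcal D$.*

**Proof:** Dualize the hypothesis and apply Taylor's formula:

$$
q'=(q')^\vee\ge(q+Z+eI)^\vee\ge q+Z-C(e+|Z|^2)I .
$$

Together with the hypothesis, this is the assertion. $\Box$

## 1.2 Perturbations of the metric

For a symmetric 2-tensor $h$, let $\|h\|_g$ be the supremum over $X$ of its operator norm relative to $g$. When convenient we identify $\mathcal D'$ with $\mathbf R^d$ by a fixed diffeomorphism. This changes the estimates below only by constants on compact sets.

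**Lemma 1.2.1** *The map $\mathcal P$ has a differential $d\mathcal P_g(h)$, continuous in $(g,h)$. For each compact $\mathcal K\subset\mathcal D'$ there are $C,\delta>0$ such that*

$$
|\mathcal P(g+h)-\mathcal P(g)-d\mathcal P_g(h)|\le C\|h\|_g^2
$$

*whenever $\mathcal P(g)\in\mathcal K$ and $\|h\|_g\le\delta$.*

**Proof:** Pointwise,

$$
|\omega|^2_{g+h}\,d\mathrm{vol}_{g+h}=\big(|\omega|_g^2+\langle B_h\omega,\omega\rangle+O(|h|^2)|\omega|_g^2\big)\,d\mathrm{vol}_g ,
$$

where $B_h$ is linear in $h$ and the constant depends only on $n$. In an orthonormal frame in which $h$ has diagonal entries $h_a$, the operator $B_h$ multiplies the monomial $e^J$ by $\frac12(\sum_{a\notin J}h_a-\sum_{a\in J}h_a)$. So $B_h$ anticommutes with the Hodge star.

Let $\omega_x$ be the $g$-harmonic representative of $x$, and set $Z(x)=\int_X\langle B_h\omega_x,\omega_x\rangle$. Then $Z\in T_{q_g}\mathcal D$. Using $\omega_x$ as a test form for $g+h$ gives

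$$
q_{g+h}\le q_g+Z+C\|h\|_g^2\,q_g .
$$

Lemma 1.1.1 now gives the estimate, with $d\mathcal H_g(h)=Z$. Continuity holds because $\omega_x$ depends continuously on $g$ in $L^2$. $\Box$

The constants here do not involve the geometry of $g$. This is what makes the following stability statement applicable to very degenerate metrics.

**Lemma 1.2.2** *Let $w_p\in\mathbf R^d$ and surjective linear maps $A_p:\mathbf R^M\to\mathbf R^d$ depend continuously on a point $p$ of a compact space. Let $C_1,\delta_0>0$. Then there is an $\varepsilon>0$ for which the following is true. Suppose that metrics $g_p(z)$, $|z|\le\delta_0$, satisfy*

$$
\|g_p(z)-g_p(0)\|_{g_p(0)}\le C_1|z|,\qquad |\mathcal P(g_p(z))-w_p-A_pz|\le C_1|z|^2+\varepsilon .
$$

1. *Every $g_p(0)$ is regular.*
2. *Suppose also that $M=d$, and that $g_p(z)$ is continuous in $(p,z)$ and affine in $z$. Then there is a continuous function $z(p)$ such that $g_p(z(p))$ is regular and $\mathcal P(g_p(z(p)))=w_p$. Moreover $z(p)=0$ whenever $\mathcal P(g_p(0))=w_p$.*

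**Proof:** Take $\varepsilon=\delta^2$ with $\delta$ small. The implied constants below are independent of $\delta$ and of the metrics. Put $F_p(z)=\mathcal P(g_p(z))$. For a unit vector $e$, Lemma 1.2.1 gives

$$
\delta A_pe=F_p(\delta e)-F_p(0)+O(\delta^2)=d\mathcal P_{g_p(0)}\big(g_p(\delta e)-g_p(0)\big)+O(\delta^2).
$$

Thus every $A_pe$ lies within $O(\delta)$ of the image of $d\mathcal P_{g_p(0)}$. The maps $A_p$ are uniformly surjective, so for small $\delta$ this image lies in no hyperplane. This proves (1).

In case (2), the same computation based at any $z$ with $|z|\le\delta$ gives $|dF_p(z)-A_p|=O(\delta)$. So $dF_p(z)$ is invertible. Since $|F_p(0)-w_p|\le\delta^2$, the map

$$
z\longmapsto z-A_p^{-1}(F_p(z)-w_p)
$$

is a uniform contraction of the ball $|z|\le\delta$ into itself. Let $z(p)$ be its fixed point. $\Box$

The last lemma of this section is the usual argument for walls in [DK, Section 4.3].

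**Lemma 1.2.3** *If $n=4$ and $b^+=1$, every metric is regular for $\Pi$.*

**Proof:** Let $\omega_+$ span the self-dual harmonic forms. The differential of $\Pi$ sends $h$ to the functional $\omega_-\mapsto\int_X\langle B_h\omega_+,\omega_-\rangle$ on the anti-self-dual harmonic forms. As $h$ runs over the trace-free tensors, $B_h$ runs over all bundle maps $\Lambda^+\to\Lambda^-$. If the differential were not onto, some $\omega_-\ne0$ would satisfy $\omega_+\otimes\omega_-\equiv0$. One of the two forms would then vanish on an open set, contrary to unique continuation. $\Box$

## 1.3 Vector fields on $\mathcal D$

Let $y\in H^l$ with $l\ge n/2$, and put $k=n-l$. Define

$$
Z_y(q)(x)=Q(x,y)^2-q(x,y)^2 .
$$

Here the first term is zero unless $\deg x=k$, and the second is zero unless $\deg x=l$. The identity $Q(x,y)=q(*x,y)$ shows that $Z_y(q)\in T_q\mathcal D$.

Let $Y_0$ be the vector field whose component in degree $j$ is $(2j-n)q$. It generates the effect of the rescaling $g\mapsto e^{-2t}g$. The fields $Y_0$ and $Z_y$ act on each factor of $\mathcal D$ separately, so they descend to $\mathcal D'$.

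Given classes $y_1,\dots,y_N$ of degree at least $n/2$, we put $Y_i=Z_{y_i}$ and consider equations

$$
\dot q=\sum_{i=0}^Na_i(t)\,Y_i(q),\qquad a_i\ge0\ \text{continuous on }[0,T]. \tag{1}
$$

Along a solution, $\dot q\le C(q+I)$. So $q$ stays bounded above, and by duality it stays bounded below. Hence solutions exist on all of $[0,T]$.

**Lemma 1.3.1** *For each compact $R\subset\mathcal D'$ there are classes $y_1,\dots,y_N$ such that:*

1. *$Y_1,\dots,Y_N$ span $T_q\mathcal D'$ for all $q\in R$.*
2. *There are continuous functions $a_0,\dots,a_N\ge0$ on $T\mathcal D'|_R$, vanishing on the zero section, with $\sum a_i(v)Y_i(q)=v$ for $v\in T_q\mathcal D'$.*

**Proof:** A tangent vector is determined by its components in degrees $k\le n/2$. For $k<n/2$, the vectors $Z_y$ with $y\in H^{n-k}$ generate the cone of semidefinite forms on $H^k$. The vector $Y_0$ is negative definite in all these degrees and zero in the middle degree.

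In the middle degree, write a tangent vector as $Z=\sum\pm q(\cdot,y_i)^2$. Then

$$
Z=\tfrac12(Z-Z\circ*)=\tfrac12\sum\mp Z_{y_i},\qquad\text{and}\qquad Z_{*y}=-Z_y .
$$

Thus the $Z_y$ span the tangent space, and together with $Y_0$ they generate it as a convex cone. Finitely many suffice at each point, and both conditions are open. So finitely many suffice on $R$.

At each point there is a relation $\sum b_iY_i=0$ with all $b_i>0$. Such a relation extends to nearby points, because the $Y_i$ span. By a partition of unity we may take $b$ continuous on $R$. Let $\ell(v)$ be the solution of $\sum\ell_iY_i=v$ of least norm. For a large constant $M$, the function $a(v)=\ell(v)+M|v|\,b$ satisfies (2). $\Box$

# Chapter 2. The Gluing Formula

## 2.1 The statement

**Definition 2.1.1** *A modification is a map $L:\mathrm{Met}\to\mathrm{Met}$ of the form $Lg=\mu g+\gamma$, where $\mu\ge0$ is a smooth function and $\gamma\ge0$ is a smooth symmetric 2-tensor. A family of modifications is continuous if $\mu$ and $\gamma$ vary continuously.*

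Compositions of modifications are modifications. Every modification satisfies

$$
\|Lg'-Lg\|_{Lg}\le\|g'-g\|_g . \tag{2}
$$

**Theorem 2.1.2 (Gluing Formula)** *Let $y\in H^l$ with $l\ge n/2$, let $\mathcal K\subset\mathcal D$ be compact, and let $\eta>0$. Then there is a $t_0>0$ for which the following holds. For every compact $\mathcal G\subset\mathrm{Met}$ with $\mathcal H(\mathcal G)\subset\mathcal K$ and every $\varepsilon>0$, there is a continuous family of modifications $G_t$, $0\le t\le t_0$, with $G_0=\mathrm{id}$, such that:*

1. *For all $g\in\mathcal G$ and all $t$,*
$$
|\mathcal H(G_tg)-\mathcal H(g)-tZ_y(\mathcal H(g))|\le\eta t+\varepsilon .
$$
2. *If $c\ge1$, $g'\le cg$, $t,t'\in[\varepsilon,t_0]$ and $t'\le ct$, then $G_{t'}g'\le c\,G_tg$.*

It is essential that $t_0$ does not depend on $\mathcal G$.

The field $Z_y$ is continuous in $y$, and $Z_{\lambda y}=\lambda^2Z_y$. By Lemma A.1, the real multiples of classes dual to connected submanifolds are dense in $H^l$. So it is enough to prove the theorem when

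$$
Q(x,y)=\int_\Sigma x\qquad(x\in H^k)
$$

for a closed, connected, oriented submanifold $\Sigma$ of dimension $k=n-l$. We fix such a $\Sigma$ for the rest of the chapter. Since $n\ge3$, its codimension satisfies $l\ge2$.

## 2.2 The metric on the tube

Identify a neighborhood of $\Sigma$ with its normal bundle $\pi:\nu\to\Sigma$. Give $\nu$ a Euclidean metric and an orthogonal connection. Let $r$ be the fiber radius, and put $N_\rho=\{r\le\rho\}$ and $N=N_1$.

Fix a metric $g_\Sigma$ of volume one, with volume form $\sigma$. For $x\in H^j$, let $\theta_x$ be the harmonic form on $\Sigma$ representing $x|_\Sigma$. Then $\theta_x=0$ for $j>k$. As $\Sigma$ is connected, $\theta_x=Q(x,y)\sigma$ for $j=k$.

The connection splits $T\nu$ into horizontal and vertical parts, with metrics $g_{\rm hor}=\pi^*g_\Sigma$ and $g_{\rm ver}$. Let $\varpi$ be the volume of the unit ball in $\mathbf R^l$. For $\alpha,t>0$, set

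$$
h_t=\alpha^2g_{\rm hor}+\beta^2g_{\rm ver},\qquad\text{where }\ \varpi\beta^l=t\alpha^k .
$$

**Lemma 2.2.1** *Given $\eta>0$, there are $\alpha,t_0,C>0$ and a closed form $\tau$ representing $y$, supported in the interior of $N$, such that the following hold in $L^2(N,h_t)$ for $0<t\le t_0$:*

- *a) $\|\pi^*\sigma\|^2=t$;*
- *b) $\|\pi^*\theta_x\|^2\le\eta t|x|^2$ if $\deg x<k$;*
- *c) $\|\tau\|^2\le(1+\eta)/t$;*
- *d) $|\langle\pi^*\sigma,\tau\rangle|\le Ct$ if $k=l$.*

**Proof:** Forms of different horizontal and vertical bidegree are orthogonal. On forms of bidegree $(i,j)$, the $L^2$ product is $\alpha^{k-2i}\beta^{l-2j}$ times its value for $\alpha=\beta=1$. Therefore

$$
\|\pi^*\theta\|^2=t\,\alpha^{2(k-j)}\|\theta\|^2_{L^2(\Sigma)}
$$

for a $j$-form $\theta$ on $\Sigma$. This gives a), and it gives b) once $\alpha$ is small. Fix such an $\alpha$.

Choose a smooth radial function $f\ge0$, compactly supported in the open unit ball of $\mathbf R^l$, with $\int f=1$ and $\int f^2\le(1+\eta/2)/\varpi$. By Lemma A.2 there is a Thom form $\tau$ whose restriction to each fiber has density $f$.

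The component of $\tau$ of bidegree $(0,l)$ has squared norm

$$
\alpha^k\beta^{-l}\int f^2\le\frac{1+\eta/2}{t}.
$$

Its component of bidegree $(i,l-i)$ has squared norm a constant times $t^{-1}(\beta/\alpha)^{2i}$. Since $\beta\to0$ as $t\to0$, c) follows.

In d), only the component of bidegree $(k,0)$ contributes. Its scale factor is $\alpha^{-k}\beta^l=t/\varpi$. $\Box$

The dilation $v\mapsto\rho v$ carries $N$ to $N_\rho$ and commutes with $\pi$. It carries $\tau$ to a form $\tau_\rho$ representing $y$, and $h_t$ to

$$
h_{t,\rho}=\alpha^2g_{\rm hor}+(\beta/\rho)^2g_{\rm ver}.
$$

So Lemma 2.2.1 holds on $(N_\rho,h_{t,\rho})$ for every $\rho\le1$, with the same constants.

## 2.3 The neck

In the coordinate $-\log r$, the region $\rho\le r\le\sqrt\rho$ is a neck of length $\frac12|\log\rho|$. When the neck is long, only the cohomology class of a form has to be matched across it.

**Lemma 2.3.1** *Let $\mathcal G\subset\mathrm{Met}$ be compact and $\varepsilon>0$. For all small $\rho$ and each $g\in\mathcal G$, every class $x$ has a closed representative $\omega_x$ such that*

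$$
\omega_x=\pi^*\theta_x\ \text{ on }N_\rho,\qquad \|\omega_x\|_g^2\le q_g(x)+\varepsilon|x|^2 .
$$

**Proof:** By compactness there are finitely many linear choices $x\mapsto\omega^0_x$ of smooth closed representatives, such that for each $g\in\mathcal G$ one of them satisfies

$$
\|\omega_x^0\|_g^2\le q_g(x)+\tfrac\varepsilon2|x|^2\quad\text{for all }x.
$$

Indeed, take the harmonic representatives for finitely many metrics in $\mathcal G$.

On $N$ we have $\omega^0_x-\pi^*\theta_x=d\zeta_x$, with $\zeta_x$ smooth and linear in $x$. In degree zero the left side vanishes and we take $\zeta_x=0$.

Fix a smooth function $\chi_0$ equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Put $\chi=\chi_0(\log r/\log\rho)$. Then $\chi=1$ on $N_\rho$, and $\chi$ is supported in $N_{\sqrt\rho}$. Since $l\ge2$,

$$
\int_X|d\chi|^2\le\frac{C}{|\log\rho|^2}\int_\rho^{\sqrt\rho}r^{l-3}\,dr\le\frac{C}{|\log\rho|}.
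$$

Hence $d(\chi\zeta_x)\to0$ in $L^2$ as $\rho\to0$, uniformly for $|x|\le1$ and $g\in\mathcal G$. Take $\omega_x=\omega_x^0-d(\chi\zeta_x)$. $\Box$

**The Proof of Theorem 2.1.2:**

Take $\alpha$, $\tau$ and $t_0\le1$ from Lemma 2.2.1. Given $\mathcal G$ and $\varepsilon$, we choose first a small $\rho$ and then a number $\rho'<\rho$ close to $\rho$. Let $\psi:X\to[0,1]$ be smooth, supported in the interior of $N_\rho$, and equal to $1$ on $N_{\rho'}$.

Put $t_1=\varpi\alpha^{-k}\rho^l$. This tends to zero with $\rho$, and $h_{t_1,\rho}=\alpha^2g_{\rm hor}+g_{\rm ver}$ is independent of $\rho$. Define

$$
G_tg=\begin{cases}\big(1-\frac t{t_1}\psi\big)g+\frac t{t_1}\psi\,h_{t_1,\rho}, & 0\le t\le t_1,\\[1mm] (1-\psi)g+\psi\,h_{t,\rho}, & t_1\le t\le t_0 .\end{cases}
$$

We may assume $t_1\le\varepsilon$. Then (2) holds, because $\beta^2$ is proportional to $t^{2/l}$ and $l\ge2$.

To prove (1), let $g\in\mathcal G$, $q=q_g$ and $q'=q_{G_tg}$. We claim that

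$$
q'\le q+tZ_y(q)+(C_2\eta t+C_3t^2+C_2\varepsilon)\,I . \tag{3}
$$

Here $C_2$ depends only on $y$ and $\mathcal K$, while $C_3$ may also depend on the data of Lemma 2.2.1. Neither depends on $\mathcal G$.

Suppose first that $t\le t_1$, and use the test form $\omega_x$ of Lemma 2.3.1. Outside $N_\rho$ the metric is $g$. On $N_\rho$ the form is $\pi^*\theta_x$, and the metric is comparable to $g$ uniformly in $\rho$. So the energy on $N_\rho$ is $O(\rho^l)|x|^2$. Also $tZ_y(q)=O(\rho^l)$. Thus (3) holds when $\rho$ is small. Fix such a $\rho$.

Now let $t_1\le t\le t_0$. On the shell $N_\rho\setminus N_{\rho'}$, the metrics $G_tg$ and their inverses are bounded independently of $\psi$. The test forms used below are bounded there by a constant times $|x|$. So for $\rho'$ close to $\rho$, the shell contributes at most $\varepsilon|x|^2$. On the rest of $N_\rho$ the metric is $h_{t,\rho}$.

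If $\deg x\ne l$, use $\omega_x$ again. Its energy outside $N_\rho$ is at most $q(x)+\varepsilon|x|^2$. By Lemma 2.2.1, its energy on the tube is at most $\eta t|x|^2$, $tQ(x,y)^2$ or $0$, according as $\deg x$ is less than, equal to or greater than $k$. This gives (3) in these degrees.

If $\deg x=l$, put $m=t\,q(x,y)$ and $x'=x-my$. Use the test form

$$
\omega_{x'}+m\tau_\rho ,
$$

which represents $x$. Its energy outside $N_\rho$ is at most

$$
q(x')+\varepsilon|x'|^2\le q(x)-2t\,q(x,y)^2+C_2(t^2+\varepsilon)|x|^2 .
$$

On the tube, the term $m\tau_\rho$ has energy at most $(1+\eta)\,t\,q(x,y)^2$. If $l>k$, then $\theta_{x'}=0$ and there is no other contribution. If $l=k$, then $\pi^*\theta_{x'}$ has energy

$$
tQ(x',y)^2=tQ(x,y)^2+O(t^2)|x|^2,
$$

and the cross term is $O(t^2)|x|^2$ by Lemma 2.2.1 d). Adding these contributions proves (3).

By Lemma 1.1.1, inequality (3) implies

$$
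|q'-q-tZ_y(q)|\le C_4(\eta t+\varepsilon)+C_5t^2
$$

when $t_0$ and $\varepsilon$ are small. Here $C_4$ depends only on $y$ and $\mathcal K$, and $C_5$ is independent of $\mathcal G$. Decrease $t_0$ so that $C_5t_0\le\eta$. Applying all this with $\eta/(C_4+1)$ and $\varepsilon/(C_4+1)$ in place of $\eta$ and $\varepsilon$ gives (1). $\Box$

**Remark:** For a curve on a surface the codimension is $l=1$, and Lemma 2.3.1 fails. This is why the Schottky problem has no counterpart in higher dimensions.

# Chapter 3. The Global Structure of the Period Map

## 3.1 Lifting of flows

Let $S$ be a compact space. Consider equation (1) with continuous coefficients $a_i:S\times[0,T]\to[0,\infty)$. Write $\varphi_{s,t}$ for its flow from time $0$ to time $t$, on $\mathcal D$ or on $\mathcal D'$.

**Proposition 3.1.1** *For every compact $\mathcal G\subset\mathrm{Met}$ and every $\varepsilon>0$, there is a continuous family of modifications $L_{s,t}$, with $L_{s,0}=\mathrm{id}$, such that:*

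1. *$|\mathcal H(L_{s,t}g)-\varphi_{s,t}(\mathcal H(g))|\le\varepsilon$ for all $g\in\mathcal G$ and all $s,t$.*
2. *If all $a_i(s,\cdot)$ vanish, then $L_{s,t}=\mathrm{id}$ for all $t$.*
3. *Suppose that $a_0\equiv0$ and that $a_i>0$ for $i\ge1$. If $c\ge1$ and $a_i(s',\cdot)\le c\,a_i(s,\cdot)$ for all $i$, then $L_{s',T}\,g\le c\,L_{s,T}\,g$.*

**Proof:** Let $\mathcal K$ be a compact neighborhood in $\mathcal D$ of all the trajectories starting in $\mathcal H(\mathcal G)$. Given a small $\eta$, choose $t_0$ so that Theorem 2.1.2 holds for $\mathcal K$, $\eta$ and each of $y_1,\dots,y_N$. Divide $[0,T]$ at times $T_j=j\Delta$, with $\Delta\cdot\max a_i\le t_0$.

On $[T_j,T_{j+1}]$ we perform $N+1$ operations in turn, each on an equal subinterval. In each, a parameter $u$ runs from $0$ to $1$. The first is the rescaling

$$
g\longmapsto e^{-2u\,a_0(s,T_j)\Delta}\,g .
$$

For $i\geq1$, operation $i$ is $G_{u\,a_i(s,T_j)\Delta}$. Here $G$ is the family which Theorem 2.1.2 provides for $y_i$, for the compact set of all metrics obtained at the end of the preceding operation, and for an error at most $\eta\Delta$. This is possible as long as those metrics have their images in $\mathcal K$.

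Put $q_j=\mathcal H(L_{s,T_j}g)$. As long as the construction continues,

$$
q_{j+1}=q_j+\Delta\sum_i a_i(s,T_j)\,Y_i(q_j)+O(\eta\Delta+\Delta^2),
$$

and the intermediate values stay within $O(\Delta)$ of $q_j$. The constants depend only on $\mathcal K$, the $y_i$ and the $a_i$.

This is Euler's method for (1), with a small error in each step. By Gronwall's inequality, the distance to the true trajectory is $O(\eta)+o(1)$ as $\Delta\to0$. Choose $\eta$ and then $\Delta$ small. By induction the values never leave $\mathcal K$, so the construction reaches time $T$, and (1) holds.

Property (2) is immediate. For (3), take the errors in Theorem 2.1.2 smaller than $\Delta\cdot\min_{i\ge1}a_i$, and apply part (2) of that theorem to one operation after another. $\Box$

## 3.2 Surjectivity and chambers

**The Proof of Theorem A:**

Identify $\mathcal D$ with $\mathbf R^d$. Fix $w\in\mathcal D$ and any metric $g$, and let $S$ be the closed unit ball about $w$. By Lemma 1.3.1, the straight paths from $\mathcal H(g)$ to the points $s\in S$ solve (1) on $[0,1]$, with coefficients continuous in $(s,t)$.

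By Proposition 3.1.1, we may arrange that the continuous map

$$
S\longrightarrow\mathbf R^d,\qquad s\longmapsto\mathcal H(L_{s,1}g),
$$

moves each point by less than $1$. It then has degree one over $w$, so it takes the value $w$. $\Box$

**Lemma 3.2.1** *For every ball $B=B(q_0,r)$, the set $\mathcal H^{-1}(B)$ is weakly contractible.*

**Proof:** For each $k<n/2$, choose classes $y_i\in H^{n-k}$ with $\sum Q(\cdot,y_i)^2=(n-2k)q_0$ on $H^k$. If $n$ is even, add a $q_0$-orthonormal basis of $H^{n/2}$. Take all the coefficients $a_0,\dots,a_N$ equal to $1$. Writing $q=q_0(A\cdot,\cdot)$, equation (1) becomes

$$
\dot A=(n-2k)(1-A)\ \text{ in degree }k<n/2,\qquad \dot A=1-A^2\ \text{ in degree }n/2 .
$$

All eigenvalues move monotonically to $1$, and those in degrees above $n/2$ are their reciprocals. So the flow $\varphi_t$ preserves $B$ and converges to $q_0$ uniformly on compact sets.

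The set $\mathcal H^{-1}(B)$ is non-empty by Theorem A. Let $f:S^j\to\mathcal H^{-1}(B)$ be continuous. Since $\mathrm{Met}$ is convex, $f$ extends to a map $D^{j+1}\to\mathrm{Met}$. Choose $T$ with $\varphi_T(\mathcal Hf(D^{j+1}))\subset B$. Then

$$
\varphi_T\big(\mathcal Hf(D^{j+1})\big)\ \cup\bigcup_{0\le t\le T}\varphi_t\big(\mathcal Hf(S^j)\big)
$$

is a compact subset of $B$.

Apply Proposition 3.1.1 to $\mathcal G=f(D^{j+1})$ with $\varepsilon$ small. The maps $L_tf|_{S^j}$ form a homotopy in $\mathcal H^{-1}(B)$, and $L_Tf$ sends the whole disc into $\mathcal H^{-1}(B)$. So $f|_{S^j}$ is null-homotopic there. $\Box$

**The Proof of Theorem B:**

We use the following theorem of McCord [M, Theorem 6]: a map is a weak homotopy equivalence if it is one over each member of a basis of open sets of the target. For open $U\subset\mathcal D$, the balls contained in $U$ form such a basis, by Lemma 3.2.1. This proves the theorem for $\mathcal H$.

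In general $\mathcal D=\mathcal D'\times\mathcal D''$ with $\mathcal D''$ contractible, and $\mathcal P^{-1}(U)=\mathcal H^{-1}(U\times\mathcal D'')$. $\Box$

## 3.3 The fibers

Identify $\mathcal D'$ with $\mathbf R^d$, and let $\mathrm{Met}^{\rm reg}$ be the set of regular metrics.

Let $g_s$ be a family of regular metrics parameterized by a disc or a sphere. A partition of unity gives tensors $h_{s,1},\dots,h_{s,d}$, continuous in $s$, which $d\mathcal P_{g_s}$ sends to the standard basis. For small $z\in\mathbf R^d$ put

$$
g_s(z)=g_s+\sum_a z_ah_{s,a}.
$$

By Lemma 1.2.1, $\mathcal P(g_s(z))=\mathcal P(g_s)+z+O(|z|^2)$.

Apply Proposition 3.1.1 to a compact set containing all these metrics. Let $L$ be one of the resulting modifications and $\varphi$ the corresponding flow map. By (2), the affine family $z\mapsto Lg_s(z)$ satisfies the hypotheses of Lemma 1.2.2, with

$$
w=\varphi(\mathcal P(g_s)),\qquad A=d\varphi_{\mathcal P(g_s)} . \tag{4}
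$$

The map $A$ is invertible. The constants $C_1$ and $\delta_0$ do not depend on the error in Proposition 3.1.1, so that error may be chosen last.

**Proposition 3.3.1** *The map $\mathcal P:\mathrm{Met}^{\rm reg}\to\mathcal D'$ is a Serre fibration.*

**Proof:** Let $g_s$, $s\in D^j$, be a family of regular metrics, and let $w_{s,t}$ be a homotopy with $w_{s,0}=\mathcal P(g_s)$. Choose a closed ball $R\subset\mathbf R^d$ containing the whole homotopy.

For $p=(s,w)\in D^j\times R$, consider the straight path from $\mathcal P(g_s)$ to $w$. By Lemma 1.3.1 it solves (1) on $[0,1]$, with coefficients continuous in $(p,t)$. These vanish when $w=\mathcal P(g_s)$.

Take $L_{p,t}$ from Proposition 3.1.1, and apply Lemma 1.2.2 (2) to the families $L_{p,1}g_s(z)$, using (4). We obtain a continuous map

$$
\Lambda(s,w)=L_{p,1}\,g_s(z(p))\in\mathrm{Met}^{\rm reg},\qquad \mathcal P(\Lambda(s,w))=w .
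$$

If $w=\mathcal P(g_s)$, then $L_{p,1}=\mathrm{id}$ and $z(p)=0$, so $\Lambda(s,w)=g_s$. Therefore $\Lambda(s,w_{s,t})$ is a lift of the homotopy starting at $g_s$. $\Box$

**Proposition 3.3.2** *The space $\mathrm{Met}^{\rm reg}$ is non-empty and weakly contractible.*

**Proof:** Let $g_s$, $s\in D^j$ with $j\ge0$, be a family of metrics which are regular for $s\in\partial D^j$. Since $\mathrm{Met}$ is convex, it suffices to deform this family into $\mathrm{Met}^{\rm reg}$ while keeping it regular on the boundary.

Choose $Y_1,\dots,Y_N$ spanning the tangent space at every $\mathcal P(g_s)$. Consider equation (1) with

$$
a_0=0,\qquad a_i=1+u_i,\qquad u\in\mathbf R^N,\ |u|\le\tfrac12 .
$$

The derivative of $u\mapsto\varphi_{u,T}(\mathcal P(g_s))$ at $u=0$ is $T(Y_1,\dots,Y_N)+O(T^2)$. Fix $T$ so small that it is surjective for every $s$.

Take $L_{u,t}$ from Proposition 3.1.1 with a small error, and consider the deformation $L_{0,t}\,g_s$. For $s\in\partial D^j$, these metrics are regular for all $t$, by (4) and Lemma 1.2.2 (1).

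For any $s\in D^j$, Proposition 3.1.1 (3), used in both directions, gives

$$
\|L_{u,T}\,g_s-L_{0,T}\,g_s\|_{L_{0,T}g_s}\le2|u| .
$$

Also $\mathcal P(L_{u,T}\,g_s)$ is as close as we wish to $\varphi_{u,T}(\mathcal P(g_s))$. So Lemma 1.2.2 (1) applies with $u$ in place of $z$, and $L_{0,T}\,g_s$ is regular. $\Box$

**The Proof of Theorem C:**

By Propositions 3.3.1 and 3.3.2, $\mathcal P:\mathrm{Met}^{\rm reg}\to\mathcal D'$ is a Serre fibration with non-empty, weakly contractible total space and contractible base. So its fibers are non-empty and weakly contractible. Lifting a homotopy from a constant map to the identity of $\mathcal D'\cong\mathbf R^d$ gives a right inverse. Part (2) follows from Lemma 1.2.3. $\Box$

## 3.4 Walls and Jacobians

**Corollary 3.4.1** *Let $n=4$ and $b^+\ge1$.*

1. *Let a spin$^c$ structure have $c_1^2<0$. The metrics for which its unperturbed Seiberg-Witten equations have no reducible solution form a space weakly equivalent to $S^{b^+-1}$.*
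2. *Let $b^+=1$. For any locally finite family of walls $c^\perp\subset\mathcal D_2$, the metrics with period in a given chamber form a non-empty, weakly contractible space.*

**Proof:** A reducible solution exists exactly when $\Pi(g)$ is orthogonal to $c_1$. Choose an orthogonal splitting $H^2=H^+\oplus H^-$ into definite subspaces with $c_1\in H^-$. Taking graphs identifies $\mathcal D_2$ with the convex set of linear maps $F:H^+\to H^-$ of norm less than one. The wall is its intersection with the linear subspace $F^*c_1=0$, which has codimension $b^+$. So the complement of the wall is homotopy equivalent to $S^{b^+-1}$.

When $b^+=1$, the chambers are open and convex in this model. Both statements now follow from Theorem B. $\Box$

**Remark:** Kotschick and Morgan [KM] proved, by analyzing the wall-crossing terms, that the $SO(3)$ invariants for $b^+=1$ depend only on the chamber of the period. Part (2) shows that two metrics in one chamber can be joined without meeting any wall.

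For $n=2m$ with $m$ odd, the Hodge star makes $H^m/H^m(X;\mathbf Z)$ an abelian variety, principally polarized by $Q$. Choosing a symplectic basis of the lattice, Theorem A gives the following.

**Corollary 3.4.2** *Let $n=2m\ge6$ with $m$ odd. Every principally polarized abelian variety of complex dimension $\frac12b_m(X)$ arises in this way from a Riemannian metric on $X$.*

# Appendix A

We prove the two topological facts used in Chapter 2.

**Lemma A.1** *Let $n\ge3$ and $k\le n/2$. The real multiples of classes of closed, connected, oriented $k$-dimensional submanifolds are dense in $H_k(X;\mathbf R)$.*

**Proof:** For $k=0$, take a point. Let $k\ge1$. By Thom [T, Chapter II], every integral homology class of a closed oriented manifold has a non-zero multiple represented by a closed oriented submanifold. It remains to make this submanifold connected.

Its codimension is at least two, so any two components can be joined by an embedded arc meeting the submanifold only at its ends. The normal bundle of the arc has rank $n-1>k$, and the Grassmannian of oriented $k$-planes in $\mathbf R^{n-1}$ is connected. So the two components can be joined by a tube along the arc, compatibly with their orientations. This preserves the homology class and lowers the number of components. $\Box$

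**Lemma A.2** *Let $\nu\to\Sigma$ be an oriented Euclidean bundle of rank $l$ over a closed manifold. Let $f$ be a smooth radial function with compact support in the open unit ball of $\mathbf R^l$, with $\int f=1$. Then there is a Thom form, supported in the open unit disc bundle, whose restriction to each fiber is $f\,dv$.*

**Proof:** Start with any Thom form $\tau_0$ supported in the open unit disc bundle. On each fiber, $f\,dv-\tau_0$ has integral zero. By the Poincaré lemma with compact supports ([BT, Section 4]), it has a compactly supported primitive in the open unit ball. Over a trivializing chart of $\Sigma$, this primitive can be chosen to depend smoothly on the base point.

A partition of unity on $\Sigma$ patches these primitives to a smooth fiberwise $(l-1)$-form. Extend it, by means of a connection, to a form $\zeta$ on $\nu$ with compact support in the open disc bundle. Then $\tau=\tau_0+d\zeta$ is the required Thom form. $\Box$
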